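\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\A{\mathbb{A}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\id{\mathrm{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title[Generic diffeomorphisms without physical measures]
{Locally generic diffeomorphisms without physical measures on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every compact connected manifold of dimension at least four with non-empty
boundary, there is a non-empty $C^1$-open set of diffeomorphisms whose generic
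elements have no physical measure: their time averages diverge at Lebesgue
almost every point.
\end{abstract}


\maketitle

\section{Introduction}

Let $f$ be a continuous map of a compact manifold. A point $w$ is
\emph{historic} if its empirical measures $\frac1n\sum_{k<n}\delta_{f^k(w)}$ do
not converge. A \emph{physical measure} is a common limit of the empirical
measures of a set of points of positive volume. The map is
\emph{non-statistical} if Lebesgue almost every point is historic; such a map
has no physical measure. Ruelle~\cite{R} and Takens~\cite{Ta} asked whether
historic behavior on a set of positive volume can be persistent. The known
examples of this behavior include:
\begin{itemize}
\item attracting heteroclinic cycles, such as Bowen's eye (see~\cite{Ga}), which
persist when corners or symmetries force the connections;
\item some quadratic maps, found by Hofbauer and Keller~\cite{HK};
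\item generic maps in a closed subset of the bifurcation locus of rational maps,
by Talebi~\cite{Tal};
\item maps with historic wandering domains, which are dense in Newhouse domains
by Kiriki and Soma~\cite{KS} and Berger and Biebler~\cite{BB}, and locally dense
in the $C^1$ topology by~\cite{Ba,KNS}.
\end{itemize}
A smooth map with non-zero exponents and no physical measure was recently
announced in~\cite{N}. None of these results gives a residual subset of an open
set of $C^1$ diffeomorphisms.

For $C^1$-generic systems, the evidence has pointed the other way. Avila and
Bochi proved that a generic map has no absolutely continuous invariant
probability~\cite{AB1}, and that a generic expanding circle map has not even a
$\sigma$-finite one~\cite{AB2}. Yet the latter map has a physical measure whose
basin has full volume, by Campbell and Quas~\cite{CQ}, and Qiu~\cite{Q} proved
the analogous result for hyperbolic attractors. In the $C^0$ topology, time
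averages generically converge almost everywhere~\cite{AA}. This leaves the basic
question of whether every $C^1$-generic diffeomorphism admits a statistical
description; compare~\cite[\S2.3]{Cr}.

We prove that on manifolds with boundary the answer is negative.

\smallskip

The setting is the one in which Kan~\cite{Ka} found robust intermingled basins.
The boundary is smooth, and all perturbations are allowed, including those that
change the dynamics on the boundary.

We do not settle the question for closed manifolds, or in dimension three. Our
construction needs exponentially many branches of the dynamics to overlap exactly
after projection along the strong stable foliation. The boundary makes this
overlap robust. Without a boundary, transversality in the sense of
Tsujii~\cite{Ts} should destroy it.

\smallskip

Here is the precise result. Let $\Diff^1(M)$ be the space of all $C^1$
diffeomorphisms of $M$, with the $C^1$ topology.

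\begin{thm}\label{t.main}
Let $M$ be a compact connected smooth manifold of dimension $d\ge4$ with
$\partial M\neq\varnothing$. There are a non-empty open set
$\cU\subset\Diff^1(M)$ and a residual set $\cR\subset\cU$ such that, for every
$f\in\cR$, Lebesgue almost every point of $M$ is historic. In particular, no
$f\in\cR$ has a physical measure.
\end{thm}

\section{Some preliminaries}

We write $|\cdot|$ for Lebesgue measure in the relevant dimension. Let
$\A=\T^1\times[0,1]$, with points $v=(x,y)$. We call $y$ the \emph{height}, and
$\{y=0\}$ the \emph{bottom}. The \emph{width} of an arc in $\A$ is the oscillation
of $x$ along a lift of it to $\R\times[0,1]$. Interiors of subsets of $M$ are taken
relative to $M$.

\subsection{The model}

Let $q_1=1/3$ and $q_2=2/3$. Choose a smooth covering $g_0$ of $\T^1$ that has a
lift equal to $4x$ outside the $\frac1{100}$-neighborhoods of these points, and
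that fixes them with derivative $1/2$. We arrange that each $q_i$ attracts a
closed interval $Q_i$ with $g_0(Q_i)\subset\operatorname{int}Q_i$, and that
$g_0'>3$ outside $\operatorname{int}(Q_1\cup Q_2)$. Write $g_0=4h_0$, where the
diffeomorphism $h_0$ is supported near $q_1$ and $q_2$.

Cutting off a Hamiltonian isotopy, we obtain an area-preserving diffeomorphism
$\Theta_1$ of $\A$ that equals $(h_0(x),y/h_0'(x))$ for small $y$, and equals the
identity near $\{x=0\}$ and $\{y=1\}$. Take $y_*>0$ small. Let $\Theta_2$ be an
area-preserving diffeomorphism, supported in a disc in $(0,1)\times(5y_*,1)$, that
sends short vertical segments around the points $(q_i,6y_*)$ to segments crossing
$\{x=1/2\}$ transversally. For $J\in(1,2]$ put
$$
\phi_0=\Sigma\circ\Theta_2\circ\Theta_1,\qquad \Sigma(x,y)=(4x,Jy/4).
$$
This map has Jacobian $J$, and near the bottom it is $(g_0(x),Jy/g_0'(x))$.
The point $p=(0,0)$ is a saddle with eigenvalues $4$ and $J/4$, and it attracts
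$\{0\}\times[0,1]$. The point $(q_i,0)$, which we also call $q_i$, is a saddle with
eigenvalues $1/2$ and $2J$. Its unstable manifold crosses $\{0\}\times(0,1)$
transversally.

We now realize $\phi_0$ in $M$. Gibbons~\cite{Gi} (see also~\cite{HO}) constructed
a diffeomorphism of $S^3$, seen as a union of two solid tori, that is a standard
degree two solenoid map on the first torus and whose inverse is such a map on the
second. Take its square. In the second torus, replace the circle map $4x$ underlying
the inverse by $g_0$. This creates sources. Removing a ball around one of them, and
multiplying by a linear contraction of $\R^{d-4}$, we get an orientation-preserving
embedding of a $(d-1)$-ball into its interior. It is isotopic to a linear
contraction, so as in~\cite{BLY} we can substitute it for each sink of the time-one
map of a Morse gradient flow on $\partial M$.

The result is a diffeomorphism $h$ of $\partial M$, isotopic to the identity, whose
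chain recurrent set is a finite union of hyperbolic basic sets. Each attractor lies
in a trapping region $\T^1\times B$, where $B\subset\R^{d-2}$ is a compact convex
neighborhood of $0$. Near that region,
$$
h(x,z)=(4x,\zeta_0(x,z)),\qquad \|\partial_z\zeta_0\|\le\kappa .
$$
By composing with a contraction of the fibers we make $\kappa$ as small as we like,
while $\|D\zeta_0\|$ stays bounded.

Take a non-negative Morse function on $M$ that vanishes exactly on $\partial M$, is
regular there, and has no interior local minimum. Its downward gradient flow,
slowed down near $\partial M$, and the isotopy from $h$ to the identity yield a
diffeomorphism that equals $(w,y)\mapsto(h(w),Jy/4)$ on a collar
$\partial M\times[0,2]$, and that has no attractor off the boundary. Each solenoid
now has a trapping region $W=\A\times B$. Precompose with
$(\Theta_2\circ\Theta_1)\times\id$ near each $W$, cut off by an isotopy in a
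slightly larger region. We obtain a smooth diffeomorphism $F$ of $M$ with
$$
F(v,z)=(\phi_0(v),\zeta_1(v,z))\quad\text{near each }W .
$$
We fix $\kappa$ so small that, near each $W$ and for all $J\in(1,2]$, the numbers
$\kappa$, $|\det DF|$ and $\kappa\sup\|D\phi_0^{-1}\|\sup\|DF\|$ are less than
$1/20$. The number $J$ will be fixed in \S\ref{s.quotient}.

\subsection{A reduction}

\begin{thm}\label{t.reduced}
Let $W$ be one of the regions above. For a generic $f$ in a $C^1$-neighborhood
$\cU$ of $F$, almost every point of $W$ is historic.
\end{thm}

This implies theorem~\ref{t.main}. Indeed, outside the regions $W$ the chain
recurrent set of $F$ consists of hyperbolic basic sets that are not attractors. For
$f$ near $F$, an orbit that enters no $W$ converges to the continuation of one of
them. For a $C^2$ diffeomorphism, the stable set of a basic set that is not an
attractor has zero volume~\cite[Theorem~4.11]{Bow2}; to apply this, extend $f$
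across $\partial M$. So the volume of the set of points that enter the interior of
some $W$ is full for a dense set of $f\in\cU$. This volume is lower semicontinuous
in $f$, hence it is full generically. Finally, being historic is a property of
orbits, and $f$ preserves null sets.

From now on we fix one region $W$.

\subsection{Quotient maps}\label{s.quotient}

\begin{lemma}\label{l.quotient}
There is $K>4$, independent of $J$, with the following property. Let
$1<J_-<J<J_+$, let $\cU$ be a small enough neighborhood of $F$, and let
$i\in\{1,2\}$. For a dense set of $f\in\cU$ there is a trapping region
$W_f\supset f(W)$, with $C^1$ coordinates $(v,z)\in\A\times B$, in which
$$
f(v,z)=(\phi(v),\zeta(v,z)),\qquad\|\partial_z\zeta\|\le1/10 .
$$
The map $\phi$ is $C^\infty$, and for some $C=C(f)$ the following hold.
\begin{enumerate}
\item[(a)] The maps $f^{\pm k}$ are $CK^k$-Lipschitz. The derivatives of order at
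most $3$ of $\phi^k$ and of its local inverses are bounded by $CK^k$. Moreover
$C^{-1}J_-^k\le\Jac\phi^k\le CJ_+^k$, and a lift $\tilde\phi$ to $\R\times[0,1]$
satisfies
$$
|\tilde\phi^k(v)-\tilde\phi^k(v')|\ge C^{-1}K^{-k}\min(1,|v-v'|).
$$
\item[(b)] On the bottom, $\phi$ is a covering $g$ of degree $4$. For $j=1,2$ it maps
$Q_j$ into its interior, and $Q_j$ is attracted to the continuation of $q_j$. Along
an orbit segment that stays near the bottom with $x\notin Q_1\cup Q_2$, the height
is multiplied by at most $C$. If such a segment lies in the bottom and has length
$k$, then $(g^k)'\ge2^k/C$ along it.
\item[(c)] The map $\phi$ is affine near the continuations of $p,q_1,q_2$, which
keep their names. In affine coordinates $(u,y)$ at $p$ and $(s,y)$ at $q=q_i$ it
reads
$$
(u,y)\mapsto(\mu u,\lambda y),\qquad (s,y)\mapsto(\alpha s,\beta y),
$$
with $\log\lambda/\log\beta$ irrational. For each small $u_0>0$, the lift of
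$g^k([0,u_0])$ has length at least a constant times $4^k$.
\item[(d)] The stable set of $p$ contains a smooth arc, the \emph{barrier}, that is
$C^0$-close to $\{0\}\times[0,1]$ and joins the two boundary circles. Some iterate
$\phi^{k_0}$ sends a point $(0,y_1)$ of the chart at $q$ to a point $(0,y_2)$ of
the chart at $p$, with $y_1,y_2>0$ and $\partial u/\partial y\ne0$. The chart at $q$
contains $(0,2y_1)$.
\item[(e)] There are an interval $I_*$ in the bottom and $k_*\ge1$ such that
$g^{k_*}(I_*)$ lies in the chart at $q$ and, for every $k\ge0$, the normal
multipliers of $\phi^{k+k_*}$ at the two endpoints of any component of
$g^{-k}(I_*)$ differ by a factor greater than $e^3\beta$.
\end{enumerate}
\end{lemma}

Here the \emph{normal multiplier} at a point of the bottom is the derivative of the
final height with respect to the initial height.

\begin{proof}
Start with a smooth $f\in\cU$. Pull back the vertical foliation by the iterates of
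$f$, in a trapping region slightly larger than $W$. By the choice of $\kappa$, the
contraction rate of the graph transform on nearly vertical plane fields, multiplied
by $\sup\|Df\|$, is less than $1$. By the $C^1$ section theorem~\cite{HPS}, the
tangent planes of these foliations converge in the $C^1$ topology. The limit is
tangent to an invariant $C^1$ foliation. Its leaves are nearly vertical graphs over
$B$, and those that meet $\partial M$ lie in $\partial M$. Let $W_f$ be the union
of the leaves through $\A\times\{0\}$. Label each point by its leaf and its
$z$-coordinate. This gives the skew product form, with $\phi$ of class $C^1$.

We keep these coordinates and perturb $\phi$ in the $C^1$ topology, preserving the
bottom; this perturbs $f$ in the $C^1$ topology. Thus we may assume that $\phi$ is
smooth and affine near the three saddles, and that $\log\lambda/\log\beta$ is
irrational.

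In the original coordinates, the $2$-planes of slope at most a suitable constant
over $\A$ form a forward invariant family. On these planes $Df$, read through the
projection to $\A$, is close to $D\phi_0$. The projection along the leaves has
distortion at most $C(f)$ on them, and it intertwines $Df^k$ and $D\phi^k$. This
gives the first order bounds in (a) and (b). The higher order bounds follow from the
chain rule, with a larger $K$.

In the universal cover, $f(\A\times\{0\})$ is a uniformly Lipschitz graph over a
planar region, so it meets each leaf at most once. Hence $\tilde\phi$ is injective.
By compactness and periodicity, each of its iterates has a uniformly continuous
inverse. Choose $k$ with $\|(D\phi^k)^{-1}\|<K^k$, enlarging $K$ if necessary. Then
$\tilde\phi^{-k}$ is $K^k$-Lipschitz at small distances, and iterating gives the
last inequality in (a).

The assertion about heights in (b) holds because $J/g_0'<2/3$ off $Q_1\cup Q_2$, and
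the old and new heights are comparable. The remaining assertions of (b), (c), (d)
hold for the model. They persist because $g$ is $C^0$-close to $g_0$ and compact
parts of the invariant manifolds of the saddles vary continuously with $f$.

For (e), take a short wandering interval $I_*=[x_-,x_+]$ in the basin of $q$ for
$g$, disjoint from $Q_1\cup Q_2$. Its forward images and its preimages shrink
exponentially. So if $I_*$ is short enough, the ratios in (e) all lie in
$[e^{-1},e]$. Precompose $\phi$ with
$$
(x,y)\mapsto\big(x,\,y+\epsilon\, b_1(x)\,y\,b_2(y/r)\big).
$$
Here $b_1,b_2$ are bump functions with values in $[0,1]$, and $b_2(0)=1$. The
function $b_1$ equals $1$ at $x_+,\dots,g^{k'}(x_+)$. It vanishes near the saddles,
and at all other images and preimages of $x_\pm$. For small $r$ this is an
$O(\epsilon)$ perturbation. It does not change $g$, and it multiplies each ratio by
$(1+\epsilon)^{k'+1}$. Take $k'$ large, and then $k_*$ larger.
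\end{proof}

We now fix the constants. Choose positive integers $C_0,C_1$ with
$$
(0.4)^{C_0}<K^{-3},\qquad 2^{C_1}\ge K^{1000C_0}.
$$
Then choose $1<J_-<J<J_+$ and $\cU$ so that
\begin{equation}\label{e.J}
J_+^{5C_1}<2,\qquad \lambda<\tfrac12,\qquad \beta>2,\qquad
1.99<\frac{\log(1/\lambda)}{\log\beta}<2.01 .
\end{equation}

\subsection{Subdividing curves}

The next lemma is a form of Yomdin's reparametrization~\cite{Y}, with the control
of distortion introduced by Burguet~\cite{Bu}.

\begin{lemma}\label{l.curves}
Let $G$ be a smooth map of a half-plane into itself, with bounded derivatives of
every order and $\|DG\|,\|DG^{-1}\|\le\Lambda$. Let $\gamma$ range over a
$C^\infty$-compact family of regular arcs, and let $\delta>0$. There are
$b\ge1$ and $\rho,C>0$, and for each $\gamma$ nested finite partitions $\cP_k$
($k=0,b,2b,\dots$) of its domain into intervals, such that:
\begin{enumerate}
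\item[(i)] on each element of $\cP_k$, the curve $G^k\circ\gamma$ has length at most
$\rho$ and its speed varies by a factor at most $2$;
\item[(ii)] if $G^j\circ\gamma$ has speed at most $D$ on a set $A$ for all $j\le k$,
where $D\ge1$, then $A$ meets at most $C(k+1)De^{\delta k}$ elements of $\cP_k$;
\item[(iii)] if $A$ lies in an element of $\cP_k$ and $G^j\gamma(A)$ has diameter at
most $\rho$ for $k\le j\le k'$, then $A$ meets at most $e^{\delta(k'-k)}$ elements
of $\cP_{k'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $r\ge2$. Call a regular curve $\gamma$ on an interval $I$ \emph{straight} if
$|I|^{j-1}\sup|\gamma^{(j)}|\le\frac1{10}\inf|\gamma'|$ for $2\le j\le r$.
Restrictions of straight curves are straight.

Let $\gamma$ be straight on $[0,1]$, of length at most $\rho$. Put
$\nu=\inf|\gamma'|$ and $\Gamma=G^b\circ\gamma$. If $\rho$ is small in terms of $b$
and $r$, the chain rule gives
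$$
|\Gamma^{(r)}|\le\Lambda^b\nu,\qquad \Lambda^{-b}\nu\le|\Gamma'|\le2\Lambda^b\nu .
$$
Cut $[0,1]$ into $\lceil(2\Lambda^{2b})^{1/(r-1)}\rceil$ equal intervals. On each
one, rescaled to unit length, the function $\Gamma'$ differs from a polynomial $P$
of degree at most $r-2$ by at most $\Lambda^{-b}\nu/2$, together with its first
$r-1$ derivatives. So $|P|$ and $|\Gamma'|$ are comparable. Unless $|P|$ is
constant, cut again wherever $|P|$ is a power of $2$. This gives
$O_r(1+b\log\Lambda)$ intervals. On each of these, rescaled, Markov's inequality for
polynomials bounds the first $r-1$ derivatives of $\Gamma'$ by $O_r(\inf|\Gamma'|)$.
A last subdivision into $O_r(1)$ equal parts makes $\Gamma$ straight. Choosing $r$
and then $b$ large, we have used at most $e^{\delta b}/10$ pieces.

Let $\cP_0$ divide $\gamma$ into straight pieces of length at most $\rho$. To pass
from $\cP_k$ to $\cP_{k+b}$, subdivide as above. Then \emph{chop} each piece that
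is longer than $\rho$ into pieces of length between $\rho/4$ and $\rho$. This
gives~(i). A set of diameter $\rho$ meets at most ten of the pieces chopped from one
straight curve, which gives~(iii).

For (ii), assign to each element meeting $A$ its most recent ancestor (possibly
itself) that was produced by chopping or belongs to $\cP_0$. By (i), that ancestor
is an interval of length at least $1/(CD)$. So there are at most $CD$ such ancestors
in each generation, and each is assigned to at most $e^{\delta k}$ elements.
\end{proof}

\subsection{Inflating a set}

Bi-Lipschitz maps that enlarge a given planar set were constructed by Fischer and
Kneuss~\cite{FK} and by Basu, Sidoravicius and Sly~\cite{BSS}. We need the following
version near the identity.

\begin{lemma}\label{l.inflate}
There is $c_0>0$ with the following property. Let $E$ be a measurable subset of a
square $Q$, with density $a$, and let $0<\epsilon<c_0$. There is a homeomorphism $H$
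of $Q$ that fixes $\partial Q$ pointwise, such that $\Lip(H-\id)\le\epsilon$ and
$H(E)$ has density at least
$$
\Phi(a):=a+c_0\epsilon\, a(1-a).
$$
\end{lemma}

\begin{proof}
We may assume $|Q|=1$. By Bogovski\u\i's theorem~\cite{Bog}, there is
$X\in W^{1,2}_0(Q,\R^2)$ with $\diver X=1_E-a$ and $\|DX\|_2^2\le Ca(1-a)$. By
Lipschitz truncation~\cite{AF,DMS}, for each $t>0$ there is a $Ct$-Lipschitz field
$X_t$, vanishing on $\partial Q$, that agrees with $X$ outside a set of measure at
most $C\|DX\|_2^2/t^2$. Here $C$ is universal. The derivatives of the two fields
agree almost everywhere on $\{X_t=X\}$. Therefore
$$
\int_E\diver X_t\ge a(1-a)\big(1-C'(1+t)t^{-2}\big).
$$
Fix $t$ large and normalize. We get a $1$-Lipschitz field $Y$, vanishing on
$\partial Q$, with $\int_E\diver Y\ge3c_0a(1-a)$ for a universal $c_0<1/2$.
Since $\int_Q\det DY=0$, we have
$$
\Big|\int_E\det DY\Big|\le\min(a,1-a)\le2a(1-a).
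$$
Take $H=\id+\epsilon Y$, and integrate
$\det DH=1+\epsilon\diver Y+\epsilon^2\det DY$ over $E$.
\end{proof}

\section{Plan of proof}

Let $V_1,V_2\subset M$ be disjoint open neighborhoods of the fixed points of $F$
that lie over $q_1,q_2$. Shrink $\cU$ so that they contain the continuations of these
points.

\begin{defn}
Let $i\in\{1,2\}$ and $j\ge1$. A continuous map $f:M\to M$ is \emph{$(i,j)$-good} if
there is $T>j$ such that
$$
\#\{0\le k<T;\ f^k(w)\in V_i\}>0.6\,T
$$
for all $w\in W$ outside a set of measure less than $1/j$.
\end{defn}

\begin{prop}\label{p.criterion}
If $f$ is $(i,j)$-good for all $i$ and $j$, then almost every point of $W$ is
historic.
\end{prop}

\begin{prop}\label{p.open}
Being $(i,j)$-good is a $C^0$-open condition.
\end{prop}

\begin{prop}\label{p.dense}
For all $i$ and $j$, the $(i,j)$-good diffeomorphisms are dense in $\cU$.
\end{prop}

\begin{proof}[Proof of theorem~\ref{t.reduced}]
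By propositions~\ref{p.open} and~\ref{p.dense}, the diffeomorphisms that are
$(i,j)$-good for all $i,j$ form a residual subset of $\cU$.
Proposition~\ref{p.criterion} applies to each of them.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.criterion}]
By Fatou's lemma, almost every $w\in W$ visits each $V_i$ with upper frequency at
least $0.6$. We may assume that $V_1$ and $V_2$ were chosen with disjoint closures.
A limit of the empirical measures of $w$ would give mass at least $0.6$ to both
closures, which is impossible.
\end{proof}

\begin{proof}[Proof of proposition~\ref{p.open}]
For fixed $T$, the inequality in the definition is an open condition on $(f,w)$.
Choose a compact set of points satisfying it, whose complement in $W$ has measure
less than $1/j$. The inequality persists on this set under $C^0$-small
perturbations.
\end{proof}

The proof of proposition~\ref{p.dense} occupies the rest of the paper. Since $\phi$
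expands area, we cannot hold orbits near $q_i$ by creating a sink. Instead we use
the cycle that goes from $q_i$ through the interior to $p$, and back to $q_i$ along
the bottom. A turn around this cycle multiplies area by a large factor, but there
are many more ways of making the last part of the trip than this factor. So we cut
the returning set into pieces, send the pieces along different itineraries, and make
their projections coincide when they come back. This produces a \emph{trap}
(step~1). Steps~2 and~3 show that the entrance of the trap has a small, but not too
small, density near most points. In step~4, repeated use of lemma~\ref{l.inflate}
raises this density nearly to $1$.

The trap is related to Bowen's horseshoe of positive measure~\cite{Bow1} (see
also~\cite{BMOS}), and the idea of prescribing itineraries after a passage along a
tangency goes back to Colli and Vargas~\cite{CV}. As in~\cite{AB2}, the perturbation
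is first made Lipschitz and is smoothed at the end.

\section{Proof of proposition~\ref{p.dense}}

Fix $i$, $j$, and a map $f$ as in lemma~\ref{l.quotient}. We work in the coordinates
of that lemma. The letter $C$, with or without a subscript, denotes constants that
depend only on $f$. Let $\epsilon>0$ be small. A \emph{displacement} is a Lipschitz
vector field $\Xi$, compactly supported in the interior of $W_f$, whose
$y$-component vanishes on $\{y=0\}$. We write $f_\Xi=f\circ(\id+\Xi)$.

\subsection{Step 1. Traps}

\begin{lemma}\label{l.trap}
There is $C_2\ge3$ such that the following holds for all large $\ell$. Put
$\sigma=K^{-3\ell}$ and $\varrho=e^{-C_2\ell}$. There are at least $(3/2)^\ell$
compact sets $S\subset W_f$, called \emph{traps}, with pairwise disjoint
$\sigma$-neighborhoods. Each has a \emph{door}
$$
D_S=\{|s|<\varrho,\ |y-y_S|<\varrho\}\subset\A,\qquad y_S=y_1+o(1),
$$
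and they have these properties.
\begin{enumerate}
\item[(i)] If $I\subset\A$ is an arc, $k\ge\ell$, and $\phi^k(I)$ has width at most
$3$, then $f^k(I\times B)$ meets at most five traps.
\item[(ii)] For every trap $S$ and every probability $\nu$ on $D_S\times B$, there
is a displacement $\Xi$, supported in $S$ and with $\Lip\Xi\le C\epsilon$, such that
the following holds for a set of points of $\nu$-measure $1-o(1)$. Among the first
$\ell^3$ iterates of the point under $f_\Xi$, a proportion at least $0.64$ lie in
$V_i$, and those that come after the first visit to $S$ lie outside
$f^{C_2\ell}(W_f)$.
\end{enumerate}
Here $o(1)\to0$ as $\ell\to\infty$, uniformly in $S$ and $\nu$.
\end{lemma}

\begin{proof}
Put $k_1=C_0\ell$ and $L=K^{-100k_1}$. Fix a point $v_*=(s_0,0)$, with $s_0\neq0$, in
the chart at $q$. Let $I=[s_0-L,s_0+L]$.

\smallskip\emph{Itineraries.}
Fix a small $u_0>0$. By (c), there are at least $4^\ell/C$ points $a\in(0,u_0)$, in
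the chart at $p$, with $g^\ell(a)=s_0$. Let $D_a=(g^\ell)'(a)$, and let $A_a$ be the
normal multiplier of $\phi^\ell$ at $a$. Their logarithms are at most
$\ell\log K+C$ in absolute value. So we can keep at least $(3.5)^\ell$ points $a$
for which $D_a$ and $A_a$ are within a factor $1+\epsilon$ of two fixed numbers $D$
and $A$.

Since $\log\lambda/\log\beta$ is irrational, there are integers $n,n'$ with
\begin{equation}\label{e.heights}
C_1\ell\le n\le C_1\ell+O_\epsilon(1),\qquad
\Big|\frac{\lambda^nAy_2}{\beta^{-n'}y_1}-1\Big|<\epsilon .
\end{equation}
By the choice of the constants, $\lambda^n\le L^{10}$ and $1.95\,n<n'<2.05\,n$.

\smallskip\emph{Turns.}
By (d), there are smooth functions $Y_1,Y_2$ near $(0,0)$ such that
$$
\phi^{k_0}(s,Y_1(s,u))=(u,Y_2(s,u)).
$$
At the origin they take the values $y_1,y_2$, and the derivatives
$b_1=\partial_uY_1$ and $b_2=\partial_sY_2$ are non-zero. By (a) and the implicit
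function theorem, there are functions $U_a,\hat A_a$ on $I\times[0,L]$ such that
$$
\phi^\ell(U_a(s',y),y)=(s',y\hat A_a(s',y)),\qquad U_a(s_0,0)=a .
$$
Their first derivatives, and the second derivatives of $U_a$, are at most
$K^{20\ell}$. In particular $\partial_{s'}U_a=(1+o(1))/D_a$ and
$\hat A_a=(1+o(1))A_a$.

A \emph{turn with itinerary $a$} is an orbit segment of $\phi$ that makes $n'$ steps
in the chart at $q$, then the $k_0$ steps above, then $n$ steps in the chart at $p$,
and then the $\ell$ steps above. Given $s\in I\cup\{0\}$ and $s'\in I$, there is such
a turn from a point $(s,y_a^-(s,s'))$ to a point $(s',y_a^+(s,s'))$. Indeed, the
equation
$$
u=\mu^{-n}U_a\big(s',\lambda^nY_2(\alpha^{n'}s,u)\big)
$$
is solved by the contraction principle, and then
$$
y_a^-=\beta^{-n'}Y_1(\alpha^{n'}s,u),\qquad
y_a^+=\lambda^nY_2\,\hat A_a(s',\lambda^nY_2),\quad\text{where }
Y_2=Y_2(\alpha^{n'}s,u).
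$$
We have $\partial_{s'}u=(1+o(1))\mu^{-n}/D_a$ and $\partial_su=o(\alpha^{n'})$.
Put $\bar y=\beta^{-n'}y_1$; note that $\bar y\le L^9$. Using~\eqref{e.heights} we
obtain
\begin{equation}\label{e.turn}
\begin{gathered}
y_a^\pm=(1+O(\epsilon))\,\bar y,\qquad
|\partial_sy_a^-|+|\partial_{s'}y_a^+|\le L^8,\\
\partial_{s'}y_a^-=(1+O(\epsilon))\,b_1\beta^{-n'}\mu^{-n}/D,\qquad
\partial_sy_a^+=(1+O(\epsilon))\,b_2\lambda^n\alpha^{n'}A .
\end{gathered}
\end{equation}
The ratio of the last two main terms is
$$
R=(b_2/b_1)\,(\alpha\beta)^{n'}(\lambda\mu)^nAD .
$$
Up to a bounded factor, $|R|$ is the Jacobian of a turn. A turn lasts less than
$4C_1\ell$ steps. So (a) and~\eqref{e.J} give
\begin{equation}\label{e.R}
J_-^\ell\le|R|\le2^\ell .
\end{equation}

A turn is $\sigma$-close to $v_*$ only at its ends. For the last $\ell$ steps, this is
because a neighborhood of $s_0$ never returns to itself under $g$. For the other
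steps it is clear.

\smallskip\emph{Sites.}
Let $w_a$ be the image under $f^{n+\ell}$ of the point $(u,y,z)=(\mu^{-n}a,0,0)$.
It lies over $v_*$. The \emph{site} of $a$ is the closed ball of radius $\sigma$
around $w_a$. During its last $\lfloor n/2\rfloor+\ell$ steps, a turn with itinerary
$a$ is within $\sqrt L$ of the projection of the orbit that ends at $w_a$. The
fibers are contracted, so every $f$-orbit over this turn ends within $C\sqrt L$ of
$w_a$.

Suppose $a\neq a'$. For some $1\le r\le\ell$, the projections of $f^{-r}(w_a)$ and
$f^{-r}(w_{a'})$ are distinct $g$-preimages of one point, so they are $1/C$ apart.
Hence $|w_a-w_{a'}|\ge K^{-\ell}/C$, which is much larger than $\sigma$.

Divide the itineraries into groups of $\lfloor|R|\rfloor$ elements, discarding a
remainder. A trap is the union of the sites of one group. By~\eqref{e.R}, there are
at least $(3/2)^\ell$ traps.

To prove (i), lift the arc. Its image under $\tilde\phi^k$ comes $\sigma$-close to at
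most five lifts of $v_*$. Suppose that two orbits starting over the arc are, at time
$k$, near the same lift and in the sites of $a$ and $a'$. By (a), during the
preceding $\ell$ steps their projections are $CK^\ell\sigma$-close to each other.
During those steps the two orbits are also $CK^\ell\sigma$-close to the orbits of
$w_a$ and $w_{a'}$. By the separation just proved, $a=a'$. This gives~(i).

\smallskip\emph{The displacement.}
Fix a trap. Single out one itinerary $a_0$ of its group. To the other
$\lfloor|R|\rfloor-1$ itineraries $a$, assign closed intervals $I_a\subset I$ of
length $|I|/|R|$, at mutual distances at least $|I|/R^2\ge L^2$. They cover all but
a proportion $2/|R|$ of $I$. Let $\tau$ map each $I_a$ affinely onto $I$, with slope
$R$.

For $a\neq a_0$, define a function $\Delta_a$ on a subset of $\A$ by
$$
\Delta_a\big(s',y_a^+(s,s')\big)=y_{a'}^-(s',\tau(s))-y_a^+(s,s')
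\qquad(s\in I_a,\ s'\in I_{a'},\ a'\ne a_0),
$$
and by $\Delta_a=0$ on the bottom. This function is $C\epsilon$-Lipschitz, by the
following consequences of~\eqref{e.turn}.
\begin{itemize}
\item By the choice of $R$, the $s$-derivative of the right-hand side is
$O(\epsilon)\,\partial_sy_a^+$. So $\partial_y\Delta_a=O(\epsilon)$.
\item For fixed $s$, both $y_a^+$ and the right-hand side have $s'$-derivative
$O(L^8)$ on each $I_{a'}$.
\item We have $|\Delta_a|\le C\epsilon\bar y$. This deals with pairs of points
over different intervals $I_{a'}$, and with pairs that have one point in the bottom.
\end{itemize}
Extend $\Delta_a$ to $\A$ with the same Lipschitz constant and the same supremum. Let
$X_a=(0,\Delta_a)$, in the coordinates $(s,y)$.

Consider a turn that starts at $(s,y_a^-(s,s'))$, with $s\in I_a$ and $s'\in I_{a'}$.
It ends at the site of $a$. There $X_a$ moves it to the start of a new turn, whose
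parameters are
$$
(s',\tau(s))\quad\text{in place of}\quad(s,s').
$$
This can be repeated as long as the $\tau$-orbits of $s$ and $s'$ are defined. Fix
$a_1\ne a_0$ in the group, and let
$$
\Omega=\{(s,y_{a_1}^-(s,s'));\ s\in I_{a_1},\ s'\in I\}.
$$
By~\eqref{e.turn} and~\eqref{e.R}, all points of $\Omega$ except a proportion
$C\ell^3/|R|=o(1)$ make at least $\ell^3$ turns.

The itinerary $a_0$ serves as the entrance. Put $y_S=\beta^{n'}y_{a_0}^-(0,s_0)$ and
$v_0=(s_0,y^+_{a_0}(0,s_0))$. The orbits starting in $D_S\times B$ reach the site of
$a_0$ after $k_0+n+\ell$ steps, and they do not meet $S$ earlier. On arrival, their
projections are within $CK^{n+\ell}\varrho$ of $v_0$. The region $\Omega$ lies between
two graphs of small slope, and both its dimensions are at least $e^{-C\ell}$. We take
the integer $C_2$ so large that $K^{n+\ell}\varrho$ is negligible compared with these
dimensions. For $t=(t_1,t_2)\in\Omega-v_0$, let
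$$
X_{a_0}=\big(t_1,\ t_2\min(1,2y/\bar y)\big).
$$
This field is $C\epsilon$-Lipschitz, and it translates the arriving points by $t$. If
$t$ is uniformly distributed, each arriving point lands, with probability $1-o(1)$,
on a point of $\Omega$ that makes $\ell^3$ turns. By Fubini's theorem, some $t$ works
for a set of $\nu$-measure $1-o(1)$. We fix it.

Finally we add a push in the $z$-direction. The fiber over $v_*$ meets
$f^{k_1}(W_f)$ in $4^{k_1}$ sets of diameter at most $C10^{-k_1}$. By the choice of
$C_0$, they cannot cover a segment of length $\epsilon\sigma$. So there are vectors
$z_a$ with $|z_a|\le\epsilon\sigma$ and $w_a+(0,z_a)\notin f^{k_1}(W_f)$. Let $\chi_a$
be a $(2/\sigma)$-Lipschitz cutoff, supported in the site of $a$ and equal to $1$ on
the concentric ball of radius $\sigma/2$. Define
$$
\Xi=\sum_a\chi_a\cdot(X_a,z_a),
$$
where $a$ runs over the group. Since $|X_a|\le CL$, we have $\Lip\Xi\le C\epsilon$.

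The orbits selected above make $\ell^3$ turns under $f_\Xi$. In each turn, all but a
bounded number of the first $n'$ iterates lie in $V_i$, and
$n'/(n'+k_0+n+\ell)>0.65$. Moreover, each turn starts within $C\sqrt L$ of a point
outside $f^{k_1}(W_f)$. By (a), such a point is at distance at least $K^{-k_1}/C$ from
$f^{k_1+1}(W_f)$. So the turn starts outside $f^{k_1+1}(W_f)$, and it stays outside
$f^{k_1+1+4C_1\ell}(W_f)$. This proves (ii), if $C_2>C_0+4C_1$.
\end{proof}

\subsection{Step 2. Most points lie on segments that become wide}

Use the coordinates $(x,\log y)$. The second component of $\phi$ is $y$ times a smooth
positive function. So $\tilde\phi$ becomes a map $G$ of a half-plane into itself that
satisfies the hypotheses of lemma~\ref{l.curves}, for some $\Lambda\geq2$. By (a), $G$
is injective and its inverse is uniformly continuous. Put $\omega=\log J_-$ and
$\theta=\omega/5$. Along an orbit segment of length $k$,
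\begin{equation}\label{e.jac}
\Jac G^k\ge C^{-1}e^{\omega k}\cdot\frac{\text{initial height}}{\text{final height}} .
\end{equation}

Let $\delta\in(0,1)$ and $N\ge1$. An open horizontal or vertical segment
$I\subset\{1/N<y<1\}$, parametrized by arc length in $\A$, is called \emph{crossing}
if $|I|<e^{-\theta N}$ and there is $k\le N$ such that:
\begin{itemize}
\item $\phi^k(I)$ has width greater than $3$;
\item for all $r\le k$, the supremum of the speed of $G^r|I$ is less than
$e^{\delta N}/|I|$.
\end{itemize}
The union of the crossing segments is open.

\begin{lemma}\label{l.crossing}
For each $\delta$, the area of this union tends to $1$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Suppose not, and let $N\to\infty$ along a subsequence. By~\eqref{e.jac}, at each point
of height at least a fixed $y_0>0$, the derivative of $G^N$ stretches one of the two
coordinate directions by at least $e^{2\theta N}$. By Fubini's theorem, for some $y_0$
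there is a horizontal or vertical segment $\gamma=\gamma_N$ in $\{y\ge y_0\}$ with the
following property. It contains a set, of length bounded away from zero, of points that
lie on no crossing segment and at which $G^N\circ\gamma$ has speed at least
$e^{2\theta N}$.

To each such point associate two functions on $[0,1]$. At $k/N$ they are $1/N$ times
the logarithms of the speed and of the height at time $k$, and in between they are
interpolated linearly. These pairs of functions lie in a compact set. Passing to a
further subsequence, we find subsets $A=A_N$ of length $e^{-o(N)}$ on which the
functions converge uniformly to Lipschitz functions $\psi_1$ and $\psi_2$. We have
$\psi_1(0)=0$, $\psi_1(1)\ge2\theta$ and $\psi_2\le0$.

\smallskip\emph{A window of linear growth.}
The running maximum of $\psi_1$ has positive derivative on a set of positive measure
where it exceeds $\theta$. So there is $t\in(0,1)$ at which both functions are
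differentiable and
$$
\psi_1(t)=\max_{[0,t]}\psi_1>\theta,\qquad\chi:=\psi_1'(t)>0 .
$$
We claim that $\psi_2'(t)\le0$. This is clear if $\psi_2(t)=0$. Otherwise, the orbits
are exponentially close to the bottom at the times $t'N$ with $t'$ near $t$. An orbit
that enters $Q_1\cup Q_2$ at such a time remains there, and reaches the chart of the
corresponding saddle in bounded time. In that chart $G$ contracts $s$ and translates
$\log y$, so the speed stops growing. This is incompatible with $\chi>0$. Hence the
orbits avoid $Q_1\cup Q_2$ at the times $t'N$ with $t'$ in a smaller neighborhood of
$t$, and the claim follows from~(b).

Take a large integer $P$. Then take $t_0>0$ so small that $t+t_0<1$,
$\Lambda^{t_0}<e^{\delta}$, and on $[t,t+t_0]$ the function $\psi_1$ is within
$t_0/P^2$ of its tangent line at $t$, while $\psi_2$ never increases by more than
$t_0/P^2$. Apply lemma~\ref{l.curves}, with $\delta'=t_0/P$ in place of $\delta$. Let
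$k=tN$, $T=t_0N$ and $k'=k+T$, rounded so that $k$ and $T/P$ are multiples of $b$.
Below, the implicit constants depend only on $f$, and $N$ is large.

By~\eqref{e.jac}, for a point of $A$ and any $r$ consecutive steps within $[k,k']$, the
tangent to the curve is stretched by $e^{\chi r+O(T/P^2)}$, and area is multiplied by
at least $e^{\omega r-O(T/P^2)}$. In orthonormal frames whose first vector is the
tangent, the derivatives are triangular with bounded entries. Expand a product of their
inverses. Over a block of $T/P$ steps, we find that the inverse derivative has
\begin{equation}\label{e.inverse}
\text{norm}\le e^{(\chi-\omega)^+T/P+O(T/P^2)},\qquad
\text{determinant}\le e^{O(T/P^2)} .
\end{equation}

\smallskip\emph{Counting.}
Remove from $A$ the endpoints of the elements of $\cP_k$. Let $I\in\cP_k$ meet $A$. By
lemma~\ref{l.curves}(i), $|I|<e^{-\theta N}$, and up to time $k'$ the speed on $I$ is
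at most $2\rho\Lambda^{T+b}/|I|<e^{\delta N}/|I|$. The interior of $I$ is not crossing,
so $G^{k'}(I)$ has width at most $3$. Hence it lies in a rectangle of size $3\times CN$.

Let $r_0=\Lambda^{-5T/P}$. Cover this rectangle by $CNr_0^{-2}$ balls of radius $r_0$,
and pull the points of $G^{k'}(A\cap I)$ back, one block at a time. The inverse of $G$
is uniformly continuous, and over one block its second derivative is at most
$C\Lambda^{3T/P}$. So on each ball the inverse differs by less than $r_0$ from its
linearization at any of the points being pulled back. By~\eqref{e.inverse}, the
preimages of these points are covered by $e^{(\chi-\omega)^+T/P+O(T/P^2)}$ balls of
radius $r_0$. After $P$ blocks, $A\cap I$ has been divided into at most
$$
e^{(\chi-\omega)^+T+O(T/P)}
$$
classes. The images of each class have diameter at most $\rho$ throughout $[k,k']$.

By lemma~\ref{l.curves}(iii), each class meets at most $e^{\delta'T}$ elements of
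$\cP_{k'}$. By (i), each of these has length at most
$e^{-N\psi_1(t)-\chi T+O(T/P^2)}$. By (ii) and the choice of $t$, the number of
intervals $I$ is at most $e^{N\psi_1(t)+\delta'N+o(N)}$. Multiplying these bounds,
$$
|A|\le\exp\big(-\min(\chi,\omega)\,T+O(T/P)\big).
$$
For large $P$ this contradicts $|A|=e^{-o(N)}$.
\end{proof}

\subsection{Step 3. From crossing segments to doors}

\begin{lemma}\label{l.door}
There is $C_3$, independent of $\epsilon$ and $\delta$, such that the following holds
for large $N$, with $\ell=\lfloor\delta N\rfloor$. Every crossing segment $I$ contains a
segment $I'$ for which there is a time $k'$, with
$\theta N/(2\log K)\le k'\le C_3N$, such that:
\begin{itemize}
\item $\phi^r(I')$ has width at most $3$ for all $r\le k'$;
\item for every trap $S$, $|I'\cap\phi^{-k'}(D_S)|>e^{-C_3\ell}|I|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $k$ be the first time at which $\phi^k(I)$ has width greater than $3$. By (a),
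$k\ge\theta N/(2\log K)$. At this time the curve goes across a fixed thin tubular
neighborhood of the barrier. A fixed iterate of $\phi$ maps that neighborhood into the
chart at $p$. It sends the barrier into $\{u=0\}$, and one side of the neighborhood into
$\{u\ge u_1\}$, for some fixed $u_1>0$. So a subarc, contained in the neighborhood at
time $k$, is mapped to an arc along which $u$ runs from $0$ to $u_1$. The total variation
of $\log y$ along this arc is at most $Ce^\ell$.

By (c), the interval $(0,u_1)$ contains at least $4^\ell/C$ components of
$g^{-\ell}(I_*)$. Let $r_1=C_4\ell$, where $C_4$ is a large integer. For each component,
choose a subarc along which $\mu^{r_1}u$ runs from one endpoint of the component to the
other, without leaving it. These subarcs are disjoint. Since $4>e$, on one of them
$\log y$ varies by at most $1$. Let $I'\subset I$ be the corresponding segment.

Iterate this subarc $r_1$ times in the chart at $p$, and then $\ell+k_*$ more times. If
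$C_4$ is large, in the second stage it is so close to the bottom that heights are
multiplied by the normal multipliers, up to a factor $1+o(1)$. By (e), we obtain an arc
in the chart at $q$ on which the range of $\log y$ has length greater than
$1+\log\beta$. Its heights lie between $e^{-CN}$ and $CK^\ell\lambda^{r_1}$. So there
is $r_2\le CN$ such that the range of $\beta^{r_2}y$ contains
$[e^{-1/2}y_1,e^{1/2}y_1]$. Shrink $I'$ so that the range is exactly this interval, and
iterate $r_2$ more times. Let $k'$ be the total time. All the intermediate arcs have
width at most $3$.

If $C_4$ is large in terms of $C_2$, then $r_2$ is so large that $|s|<\varrho$ on
$\phi^{k'}(I')$. Hence this arc goes through every door. The last $r_2$ steps increase the
speed, in the coordinates $(x,\log y)$, by a bounded factor. So the final speed is at
most $C\Lambda^{r_1+\ell}e^{\delta N}/|I|$. Since a door has height $2\varrho$, the
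required lower bound follows.
\end{proof}

\subsection{Step 4. Steering}

Let $Z=W_f\setminus f(W_f)$. The sets $f^k(Z)$ are pairwise disjoint, which allows us to
use a different perturbation at each time.

\begin{lemma}\label{l.steer}
There are $c_\epsilon,C_\epsilon>0$ such that the following holds for large $m$. Let
$E\subset\A$ be open. Let $E^*$ be the union of the open horizontal and vertical
segments of length less than $e^{-C_\epsilon m}$ in which $E$ has density greater than
$e^{-c_\epsilon m}$. Suppose that $|E^*|>1-\epsilon$. Then there is a displacement $\Xi$,
supported in $f^m(W_f)\setminus f^{2m}(W_f)$ and with $\Lip\Xi\le3\epsilon$, such that
$$
f_\Xi^{2m}(w)\in f^{2m}(E\times B)\qquad\text{and}\qquad
|f_\Xi^k(w)-f^k(w)|<K^{-m}\quad(0\le k\le2m)
$$
for all $w\in Z$ outside a set of measure $C\epsilon$.
\end{lemma}

\begin{proof}
Let $r=K^{-20m}$, and identify $\A$ with $(0,1)^2$ up to a null set. The \emph{squares of
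level $m$} are the maximal open dyadic squares of side at most $r$ in
$\tilde\phi^m((0,1)^2)$. For $m\le k<2m$, the squares of level $k+1$ are the maximal open
dyadic squares of side at most $r$ in the sets $\tilde\phi(Q)$, where $Q$ has level $k$.
The preimages under $\tilde\phi^k$ of the squares of level $k$ are the \emph{cells} of
level $k$. They form nested partitions of $\A$, up to null sets. By (a), the Jacobian of
$\phi^k$ varies by a factor $1+o(1)$ on each cell of level $k$.

\smallskip\emph{Most cells are not too small.}
Let $l_k(v)$ be the side of the square of level $k$ that contains $\tilde\phi^k(v)$, and
let $d_k(v)$ be the distance from this point to the boundary of the square. Then
$l_{k+1}\ge d_k/C$. Conditionally on the cell of level $k$, the probability that
$d_k\le t\,l_k$ is at most $Ct$. Also $\int\log(1/l_m)\le Cm$. It follows that
$\int\log(1/d_{2m})\le Cm$. So $d_{2m}\ge e^{-Cm/\epsilon}$ outside a set of area
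$\epsilon$. Let $E'$ be the set of points of $E^*$ that satisfy this bound; then
$|E'|>1-2\epsilon$.

If $C_\epsilon$ is large, each segment of length less than $e^{-C_\epsilon m}$ through a
point of $E'$ lies in a single cell of level $2m$. On a line, every finite family of
intervals has a subfamily with the same union and with overlap at most two. Apply this on
horizontal and on vertical lines. For each cell $\Pi$ of level $2m$ we get
\begin{equation}\label{e.leaf}
|E\cap\Pi|\ge a_{2m}|E'\cap\Pi|,\qquad a_{2m}:=e^{-c_\epsilon m}/4 .
\end{equation}

\smallskip\emph{Backward induction.}
Put $E_{2m}=E$, and suppose that $E_{k+1}$ has been defined. In each square $Q$ of level
$k$, apply lemma~\ref{l.inflate} to $Q\cap\tilde\phi^k(E_{k+1})$. The resulting maps,
extended by the identity, form a homeomorphism $H_k$ of the plane. It satisfies
$\Lip(H_k^{-1}-\id)\le2\epsilon$ and $|H_k^{-1}-\id|\le2r$. Let
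$E_k=\tilde\phi^{-k}H_k\tilde\phi^k(E_{k+1})$.

The function $\Phi$ is increasing and concave on $[0,1]$, and $\Phi(0)=0$. So
$\Phi(at)\ge\Phi(a)\,t$ for $t\in[0,1]$. By induction from~\eqref{e.leaf}, every cell $\Pi$
of level $k$ satisfies
$$
|E_k\cap\Pi|\ge a_k|E'\cap\Pi|,\qquad a_k=(1-o(1))\,\Phi(a_{k+1}).
$$
If $a_{k+1}\le1-\epsilon$ then $a_k\ge(1+c_0\epsilon^2/2)\,a_{k+1}$. If
$a_{k+1}\ge1-\epsilon$ then $a_k\ge1-\epsilon$. Take
$c_\epsilon=\frac12\log(1+c_0\epsilon^2/2)$. Then $a_m\ge1-\epsilon$, and so
$|E_m|\ge1-3\epsilon$.

\smallskip\emph{Realization.}
Fix a smooth cutoff $\chi$, independent of $m$ and compactly supported in
$\operatorname{int}Z\cap\{y>0\}$. Choose it equal to $1$ near a compact set $Z'$ with
$|Z\setminus Z'|<\epsilon$. For $w=(v,z)\in Z$ and $m\le k<2m$, put
$$
\Xi(f^k(w))=\chi(w)\cdot\big((H_k^{-1}-\id)(\tilde\phi^k(v)),\,0\big),
$$
and put $\Xi=0$ elsewhere. The local Lipschitz constant of $\Xi$ is at most
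$2\epsilon+O_\epsilon(K^{2m}r)\le3\epsilon$. The same bound then holds globally.

Let $w\in Z'$, and write $f_\Xi^k(w)=f^k(w_k)$. Each step moves $w_k$ by at most
$CK^{2m}r$. So $\chi(w_k)=1$ throughout, and the orbit stays $K^{-m}$-close to that of
$f$. For $m\le k<2m$, the projections $v_k$ of the points $w_k$ satisfy
$v_{k+1}=\tilde\phi^{-k}H_k^{-1}\tilde\phi^k(v_k)$. Hence $v_m\in E_m$ implies
$v_{2m}\in E$. Since $w_m=w$, the lemma follows.
\end{proof}

\subsection{Step 5. Choosing a trap, and smoothing}

Choose $\theta'>0$, and then $\delta>0$, so small that
$$
C_\epsilon\theta'<\theta,\qquad4\theta'\log K<\theta,\qquad
C_3\delta<c_\epsilon\theta',\qquad C_2\delta<\theta' .
$$
Let $N$ be large, $m=\lfloor\theta'N\rfloor$ and $\ell=\lfloor\delta N\rfloor$. For each
trap $S$, let $E_S$ be the open set of $v\in\A$ for which there is $k'\in[2m,C_3N]$ with
$$
\phi^{k'}(v)\in D_S,\qquad f^r(\{v\}\times B)\cap S=\varnothing\quad\text{for }2m\le r\le k' .
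$$

By lemmas~\ref{l.door} and~\ref{l.trap}(i), each crossing segment is contained in $E_S^*$
for all but $O(N)$ traps $S$. Also, up to time $2m$, the $f$-orbit of any point of $Z$
meets the $\sigma$-neighborhoods of at most $2m+1$ traps. There are exponentially many
traps. By averaging and lemma~\ref{l.crossing}, we can fix a trap $S$ such that:
\begin{itemize}
\item $|E_S^*|>1-\epsilon$;
\item outside a subset of $Z$ of measure $\epsilon$, the $f$-orbits avoid the
$\sigma$-neighborhood of $S$ up to time $2m$.
\end{itemize}

Let $\Xi_1$ be the displacement that lemma~\ref{l.steer} gives for $E_S$. Note that
$K^{-m}<\sigma$, and that $\Xi_1$ vanishes on $f^{2m}(W_f)$. So, for all $w\in Z$ outside a
set of measure $C\epsilon$, the $f_{\Xi_1}$-orbit of $w$ is in $D_S\times B$ at some time in
$[2m,C_3N]$, and has not met $S$ by then. Let $\nu$ be the distribution of its position at
the first such time. Let $\Xi_2$ be the displacement that lemma~\ref{l.trap}(ii) gives for
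$\nu$, and put $\Xi=\Xi_1+\Xi_2$.

The two displacements do not interfere along the orbits under consideration. Before its
first visit to $S$, an orbit does not feel $\Xi_2$. From time $2m$ up to that visit, it lies
in $f^{2m}(W_f)$, where $\Xi_1=0$. After that visit, for as long as
lemma~\ref{l.trap}(ii) applies, it lies outside $f^{C_2\ell}(W_f)\supset f^m(W_f)$, where
again $\Xi_1=0$.

Let $T=\ell^3$, so that $N=o(T)$. We conclude that for all $w\in Z$ outside a set of measure
$C\epsilon$, the $f_\Xi$-orbit of $w$ agrees with its $f$-orbit up to time $m$, and has at
least $0.63\,T$ of its first $T$ points in $V_i$.

Since $f$ contracts volume on $W_f$, the sets $f^k(Z)$ with $k\ge-1$ cover almost all of $W$.
A fixed finite number of them cover $W$ up to measure $1/(2j)$, and a bounded shift of time
has a negligible effect on the frequencies. Hence $f_\Xi$ is $(i,j)$-good, provided that
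$\epsilon$ is small and $N$ is large.

It remains to smooth $\Xi$. Extend it across $\{y=0\}$, with the $y$-component odd and the
other components even. Convolve it with a narrow smooth kernel that is even in $y$. The new
field $\Xi'$ is $C^1$, tangent to $\partial M$, compactly supported in the interior of $W_f$,
and uniformly close to $\Xi$. Its $C^1$ norm is at most $C\epsilon$. So $f_{\Xi'}$ is a
diffeomorphism of $M$, and it tends to $f$ in the $C^1$ topology as $\epsilon\to0$. By
proposition~\ref{p.open}, it is $(i,j)$-good if the kernel is narrow enough. The maps $f$ of
lemma~\ref{l.quotient} are dense in $\cU$, so proposition~\ref{p.dense} is proved. \qed

\end{document}
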